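\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{Projections of singular product measures with applications to the least singular value of random matrices at all scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when the least singular value of a large matrix with i.i.d.\ entries of mean zero and variance one satisfies $\P(\sigma_n\le \eps n^{-1/2})\le C\eps$ for every $\eps>0$, with no additive error. This happens if and only if the distribution function of the entries is H\"older continuous with some positive exponent. No density is needed. For subgaussian entries, the same condition is equivalent to Edelman's limit law holding with relative error $o(1)$ uniformly in $\eps$. We also remove the additive error for symmetric matrices and prove a Wegner estimate for them at all scales. The proofs rest on a projection theorem for singular product measures, which we derive from the sum-product phenomenon.
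\end{abstract}

\section{Introduction}

Let $A_n$ be an $n\times n$ matrix whose entries are independent copies of a real random variable $\xi$, and let
$$\sigma_n(A_n)=\min_{|x|=1}|A_nx|$$
be its least singular value. We call $\xi$ \emph{normalized} if it has mean $0$ and variance $1$. The benchmark is the standard Gaussian case, in which Edelman (\cite{Ede88}) showed that
\begin{equation}\label{edelman}
\P\big(\sigma_n(A_n)\le \eps n^{-1/2}\big)\le\eps\qquad\text{for all }\eps>0,
\end{equation}
and that the left side converges to
$$\Psi(\eps)=1-e^{-\eps-\eps^2/2}.$$
Tao and Vu (\cite{TV10}) proved that the same convergence holds, uniformly in $\eps$, for every normalized $\xi$ with sufficiently many moments.

Spielman and Teng (\cite{ST02}) conjectured that \eqref{edelman} holds for random signs after an exponentially small term is added. Up to a constant factor, this was proved for subgaussian entries by Rudelson and Vershynin (\cite{RV08}), and in the following generality by Rebrova and Tikhomirov (\cite{RT18}).

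\begin{theorem}\label{RV}
If $\xi$ is normalized, there are $C>0$ and $0<q<1$ such that for all large $n$ and all $\eps>0$,
$$\P\big(\sigma_n(A_n)\le \eps n^{-1/2}\big)\le C\eps+q^n.$$
\end{theorem}

Sah, Sahasrabudhe and Sawhney (\cite{SSS25}) obtained the asymptotically correct constant.

\begin{theorem}\label{SSS}
If $\xi$ is normalized and subgaussian, there is $0<q<1$ such that for every sequence $\eps_n\to0$,
$$\P\big(\sigma_n(A_n)\le \eps_n n^{-1/2}\big)=(1+o(1))\eps_n+O(q^n).$$
\end{theorem}

These estimates stop improving once $\eps$ falls below $q^n$. In particular, they do not bound any moment of $\|A_n^{-1}\|$. If $\xi$ has an atom, then $A_n$ is singular with positive probability and an additive term is unavoidable. At the other extreme, the term is known to be absent for Gaussian and, more generally, log-concave entries, even after a deterministic shift (\cite{SST06}, \cite{Tik20}). This leaves the problem of deciding for which $\xi$ it can be removed. To our knowledge, every earlier bound that is linear in $\eps$ at all scales assumes a density, and the answer was not known for the Cantor distribution.

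We solve this problem. The necessary and sufficient condition is that $\xi$ be \emph{H\"older}, meaning that for some $0<s\le 1$ and $K\ge1$,
\begin{equation}\label{holder}
\P(|\xi-x|\le\rho)\le K\rho^s\qquad\text{for all }x\in\R,\ \rho>0.
\end{equation}
Such a variable may be supported on a set of arbitrarily small positive dimension, and its characteristic function $\varphi(x)=\E e^{ix\xi}$ need not tend to zero. Conditioning on all entries but one gives only the power $\eps^s$.

We write $W_n$ for the symmetric matrix whose entries on and above the diagonal are independent copies of $\xi$. We allow a deterministic real shift $M$, assumed symmetric when it is added to $W_n$, and we put $N=n+\|M\|$. The positive constants $c$ and $n_0$ depend only on $s$, while $C$ depends only on the law of $\xi$. Their values may change from line to line. We abbreviate $X\le CY$ by $X\lesssim Y$, and $X\le N^CY$ by $X\lessapprox Y$.

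The distance from a row of $A_n$ to the span of the others is governed by a projection of a product measure. The direction of projection is random, but its law is singular too, so theorems about Lebesgue almost every direction do not apply. We prove the following substitute.

\begin{theorem}\label{projection}
Let $\xi$ have finite variance and satisfy \eqref{holder}, and let $n\ge n_0$. Let $H=A_n+M$ or $H=W_n+M$, and let $F\subset\R^n$ be a fixed subspace of dimension at most $cn$. If $t\ge N^C$, then with probability at least $1-t^{-cn}$,
$$\prod_{j=1}^n|\varphi(\theta_j)|\le|\theta|^{-cn}\qquad\text{for all $\theta\in\R^n$ with $H\theta\in F$ and $|\theta|\ge t$.}$$
\end{theorem}

\begin{remark}
Take $H=A_n$ and $F=\R e_n$, and let $\mu$ be the law of $\xi$. It follows that the projection of $\mu^{\otimes n}$ onto the normal to $n-1$ independent samples of $\mu^{\otimes n}$ almost surely has a density with $\lfloor cn\rfloor-2$ continuous derivatives.
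\end{remark}

The strategy of showing that normal vectors are unstructured comes from \cite{RV08}. We count exceptional directions by a greedy selection, as in the inverse Littlewood--Offord theory of Tao and Vu (\cite{TV09}). The count obtained from Plancherel's theorem only balances the probability that a given direction is normal. The new ingredient, Lemma \ref{expansion}, improves this count by a power.

\begin{theorem}\label{linear}
Let $\xi$ have finite variance and satisfy \eqref{holder}, and let $n\ge n_0$. For every $M$ there is a number $0\le\lambda\le N^C$ such that
$$\big|\P(\sigma_n(A_n+M)\le\eps)-\lambda\eps\big|\le N^C\eps^{1+s/60}\qquad\text{for all }0<\eps\le1.$$
\end{theorem}

\begin{corollary}\label{main}
Let $\xi$ be normalized.
\begin{itemize}
\item If $\xi$ satisfies \eqref{holder}, then for every $n\ge n_0$,
\begin{equation}\label{noerror}
\P\big(\sigma_n(A_n)\le \eps n^{-1/2}\big)\le C\eps\qquad\text{for all }\eps>0.
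\end{equation}
\item If $\xi$ satisfies \eqref{holder} and is subgaussian, then
\begin{equation}\label{universal}
\lim_{n\to\infty}\ \sup_{\eps>0}\left|\frac{\P\big(\sigma_n(A_n)\le \eps n^{-1/2}\big)}{\Psi(\eps)}-1\right|=0.
\end{equation}
In particular, \eqref{noerror} holds with $C=1+o(1)$.
\item Conversely, if \eqref{noerror} holds for a single $n\ge2$, or if \eqref{universal} holds, then $\xi$ is H\"older.
\end{itemize}
\end{corollary}

\subsection{Applications to symmetric matrices}

Improving on work of Vershynin (\cite{Ver14}), Campos, Jenssen, Michelen and Sahasrabudhe (\cite{CJMS24}) proved that for normalized subgaussian $\xi$ there are $C>0$ and $0<q<1$ with
\begin{equation}\label{CJMS}
\P\big(\sigma_n(W_n)\le \eps n^{-1/2}\big)\le C\eps+q^n\qquad\text{for all }\eps>0.
\end{equation}
Linear bounds for the expected number of eigenvalues in an arbitrarily short interval are called Wegner estimates. Wegner's argument (\cite{Weg81}) requires a bounded density, and the sharper estimates for Hermitian Wigner matrices in \cite{ESY10} and \cite{MS11} require a smooth one. We show that \eqref{holder} suffices for a linear bound.

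\begin{theorem}\label{wegner}
Let $\xi$ have finite variance and satisfy \eqref{holder}, and let $n\ge n_0$. Then the expected eigenvalue counting measure of $W_n+M$ has a continuous density $\varrho$, and for $E,E'\in[-1,1]$,
$$\varrho(E)\le N^C,\qquad|\varrho(E)-\varrho(E')|\le N^C|E-E'|^{s/32}.$$
\end{theorem}

Other energies are covered by adding a multiple of the identity to $M$.

\begin{corollary}\label{mainsym}
Let $\xi$ be normalized and subgaussian. If $\xi$ satisfies \eqref{holder}, then for every $n\ge n_0$,
$$\P\big(\sigma_n(W_n)\le \eps n^{-1/2}\big)\le C\eps\qquad\text{for all }\eps>0.$$
Conversely, if this holds for a single $n\ge2$, then $\xi$ is H\"older.
\end{corollary}

\begin{remark}
The size $n_0$ must grow as $s\to0$, since we show below that \eqref{noerror} forces \eqref{holder} with exponent $\frac1{2n}$. We do not determine the optimal growth, nor the sharp constant in Corollary \ref{mainsym}. Some dependence on $\|M\|$ is also necessary. Indeed, if $M=\operatorname{diag}(-x,L,\dots,L)$ and $L\to\infty$, then $\sigma_n(A_n+M)$ converges in law to $|\xi-x|$. A linear bound uniform in $M$ would therefore force $\xi$ to have a bounded density.
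\end{remark}

\section{Proofs of main results}

Except in the converse statements, $\xi$ has finite variance and satisfies \eqref{holder}. We set $\kappa=s/10$.

\subsection{Proof of the projection estimate (Theorem \ref{projection})}

The sum-product phenomenon enters through the next theorem. It is due to Bourgain (\cite{Bou10}) for large $k$, and to Orponen, de Saxc\'e and Shmerkin (\cite{OSS23}) in the form stated.

\begin{theorem}\label{products}
Let $0<u\le1$ and $ku>1$. There is $\tau_0=\tau_0(u,k)\in(0,1]$ with the following property. Suppose that $Y_1,\dots,Y_k$ are independent with a common law $\omega$ on $[-1,1]$, and that $\iint|x-y|^{-u}d\omega(x)d\omega(y)<\infty$. Then $|\E e^{ixY_1\cdots Y_k}|\le|x|^{-\tau_0}$ for all sufficiently large $|x|$.
\end{theorem}

Let $a=\xi-\xi'$, where $\xi'$ is an independent copy of $\xi$. Then $a$ also satisfies \eqref{holder}. Put $k=\lceil3/s\rceil$ and
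$$b=\frac{a_1\cdots a_k}{a_1'\cdots a_k'},$$
where all the factors are independent copies of $a$.

\begin{lemma}\label{decay}
There is $0<\tau<1$, depending only on $s$, such that $|\E e^{ixb}|\lesssim|x|^{-\tau}$.
\end{lemma}

\begin{proof}
For $j\ge0$, let $\omega_j$ be the restriction to $[-\frac12,\frac12]$ of the law of $2^{-j}a$. Let $\omega$ be the probability measure proportional to $\sum_j4^{-j}\omega_j$. Then $\omega(I)\lesssim|I|^s$ for every interval $I$, and $\omega_j=h_j\omega$ with $0\le h_j\lesssim4^j$. Let $y_l,y_l'$ be independent samples of $\omega$. Truncating each $a_l$ at $2^{j-1}$ gives
$$\E e^{ixa_1\cdots a_k}=\E\Big[e^{i2^{jk}xy_1\cdots y_k}\prod_{l=1}^kh_j(y_l)\Big]+O(2^{-j}).$$
Apply the Cauchy--Schwarz inequality once in each variable to remove the factors $h_j$. The expectation on the right has modulus
$$\lesssim4^{jk}\,\big|\E e^{i2^{jk}x(y_1-y_1')\cdots(y_k-y_k')}\big|^{2^{-k}}\lesssim4^{jk}|x|^{-\tau_02^{-k}},$$
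by Theorem \ref{products} with $u=s/2$. Put $\tau=\tau_02^{-k}/(2k+1)$, and for $|x|\ge1$ choose $j$ with $2^j\le|x|^\tau<2^{j+1}$. We obtain $|\E e^{ixa_1\cdots a_k}|\lesssim|x|^{-\tau}$, and this is trivial for $|x|<1$. The lemma follows by conditioning on the denominator of $b$, since $\E|a|^\tau<\infty$.
\end{proof}

Put $\beta=\tau/k$. The point of the next lemma is that the exponent of $Z$ is strictly smaller than $-1$.

\begin{lemma}\label{expansion}
Let $\nu$ be a probability measure on $\R$ with density at most $1/Z$, and let $D\ge1$. Then the set
$$V=\Big\{v\in\R:\ D^{-1}\le|v|\le3,\ \ \int|\varphi(xv)|\,d\nu(x)\ge D^{-1}\Big\}$$
has Lebesgue measure $|V|\lesssim D^{18/s}Z^{-1-\beta}$.
\end{lemma}

\begin{proof}
Let $\widehat\nu(v)=\int e^{ixv}d\nu(x)$ and $f=|\widehat\nu|^2$. Then $0\le f\le1$, and $\int f\le2\pi/Z$ by Plancherel's theorem. For $v\in V$,
$$D^{-2}\le\int|\varphi(xv)|^2d\nu(x)=\E\,\widehat\nu(av),$$
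and hence $\E f(av)\ge D^{-4}$. Put $\rho=(2K)^{-1/s}D^{-1-4/s}$ and $f_0=f\,1_{\{|v|\ge\rho\}}$. For $v\in V$ we have $\P(|av|<\rho)\le K(\rho D)^s=\frac12D^{-4}$, so
\begin{equation}\label{lower}
\E f_0(av)\ge\tfrac12D^{-4}\qquad(v\in V).
\end{equation}

We work in $L^2(\R,dv/|v|)$. The operator $Ug(v)=\E g(av)$ is a contraction of this space, with adjoint $U^*g(v)=\E g(v/a)$. Thus $(U^*U)^kg(v)=\E g(bv)$. By Lemma \ref{decay} and the bound on the density of $\nu$,
$$(U^*U)^kf_0(v)\le\E f(bv)=\iint\E e^{ibv(x-x')}d\nu(x)d\nu(x')\lesssim(Z|v|)^{-\tau}.$$
Since $\|f_0\|^2\le\int f_0\,dv/|v|\lesssim(\rho Z)^{-1}$, we also get $\langle(U^*U)^kf_0,f_0\rangle\lesssim(\rho Z)^{-1-\tau}$. H\"older's inequality for the spectral measure of $U^*U$ now gives
$$\|Uf_0\|^2\le\|f_0\|^{2-2/k}\,\langle(U^*U)^kf_0,f_0\rangle^{1/k}\lesssim(\rho Z)^{-1-\beta}.$$
By \eqref{lower}, $|V|\le12D^8\|Uf_0\|^2\lesssim D^8\rho^{-2}Z^{-1-\beta}\lesssim D^{18/s}Z^{-1-\beta}$.
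\end{proof}

We shall use the following fact twice. If $L$ is a $d$-dimensional subspace of a coordinate space, there are a set $P$ of $d$ \emph{pivot} indices and coefficients $|c_{il}|\le1$ such that
\begin{equation}\label{pivot}
y_i=\sum_{l\in P}c_{il}y_l\qquad\text{for all $y\in L$ and all $i$.}
\end{equation}
To see this, choose a $d\times d$ minor of largest modulus in a basis matrix of $L$ and apply Cramer's rule.

The next lemma is a simple form of the no-gaps delocalization of \cite{RV16}.

\begin{lemma}\label{nogaps}
Let $H=A_n+M$ or $H=W_n+M$. Let $1\le r<n$, and let $F$ be a fixed subspace with $\dim F\le r/2$. The probability that some $v$ with $|v|\ge\frac12$ and at least $r$ zero coordinates satisfies $\dist(Hv,F)\le\rho$ is at most
$$n^{r+1}\big(K(2n^2\rho)^s\big)^{r/2}.$$
\end{lemma}

\begin{proof}
Fix a set $I$ of $r$ zero coordinates and an index $j\notin I$ with $|v_j|\ge\frac1{2\sqrt n}$. There are at most $n^{r+1}$ choices. Delete the $j$th coordinate from $F$ and from every column of $H$. In both models, the shortened $j$th column $X\in\R^{n-1}$ has independent entries and is independent of the other shortened columns. It lies within $2\sqrt n\rho$ of the span $L$ of $F$ and the columns outside $I\cup\{j\}$. This span has codimension at least $r/2$.

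By \eqref{pivot}, $|X_i-\sum_{l\in P}c_{il}X_l|\le2n^2\rho$ for each of the at least $r/2$ indices $i\notin P$. Condition on $L$ and on $(X_l)_{l\in P}$, and apply \eqref{holder}.
\end{proof}

For the applications we need a localized version of Theorem \ref{projection}. Given $0<\eta\le1$, let $\mathcal D_\eta$ be the partition of $\R$ into the intervals $[l\eta,(l+1)\eta)$, and define
$$m_\eta(x)=\sum_{I\in\mathcal D_\eta}\big|\E\,1_I(\xi)e^{ix\xi}\big|.$$
Since $|\varphi|\le m_\eta\le1$, Theorem \ref{projection} follows from the case $\eta=1$ of the next statement.

\begin{proposition}\label{local}
Let $H$ and $F$ be as in Theorem \ref{projection}, and let $t\ge N^C\eta^{-1/\kappa}$. With probability at least $1-t^{-cn}$, every $\theta$ with $H\theta\in F$ and $|\theta|\ge t$ satisfies
$$m_\eta(\theta_j)\le|\theta|^{-\kappa/2}\qquad\text{for at least $3n/4$ indices }j.$$
\end{proposition}

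\begin{proof}
It is enough to treat $t\le|\theta|\le2t$ and then sum over dyadic ranges. Set
$$\gamma=\frac{s\kappa\beta}{1000},\qquad D=t^\gamma,\qquad r=\lceil\gamma n\rceil,\qquad\ell=n-4r.$$
We may assume that $n\ge4/\gamma^2$ and $\dim F\le r/2$. Then $4/\gamma\le r\le2\gamma n$ and $\ell\ge n/2$. By increasing the exponent $C$ in the hypothesis, we may also assume that $D$ exceeds any prescribed power of $N$.

\medskip
\emph{Step 1. The exceptional frequencies are sparse.} Let
$$S=\{x\in[-2t,2t]:m_\eta(x)>t^{-\kappa}\},$$
and let $S^+$ be its $1$-neighborhood. For $I\in\mathcal D_\eta$, comparison with the Fej\'er kernel gives
$$\int_{-3t}^{3t}\big|\E\,1_I(\xi)e^{ix\xi}\big|^2dx\lesssim t\,\P\big(\xi\in I,\ |\xi-\xi'|\le t^{-1}\big)\lesssim t^{1-s}\,\P(\xi\in I).$$
Since $\xi$ has finite variance, Cauchy--Schwarz gives $\sum_I\P(\xi\in I)^{1/2}\lesssim\eta^{-1/2}\le t^{\kappa/2}$. Therefore
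$$\int_{-3t}^{3t}m_\eta(x)\,dx\lesssim t^{1-s/2+\kappa/2}=t^{1-9\kappa/2}.$$
The function $m_\eta$ is Lipschitz with constant $\E|\xi|$. Each point of a maximal $1$-separated subset of $S$ thus contributes $\gtrsim t^{-2\kappa}$ to this integral. Hence $|S^+|\lesssim t^{1-5\kappa/2}$, and in particular
\begin{equation}\label{sparse}
|S^+|\le t^{1-\kappa}.
\end{equation}
Call a vector $v$ \emph{bad} if $1\le|v|\le2$, $Hv\in F$, and $tv_j\in S$ for at least $n/4$ indices $j$. We must show that a bad vector exists with probability at most $t^{-cn}$.

\medskip
\emph{Step 2. Large entries and small coordinates.} Call an index \emph{heavy} if the corresponding row or column of $H$ has an entry of modulus greater than $D^{1/2}$, and \emph{light} otherwise. If more than $2r$ indices are heavy, then at least $r$ of the independent copies of $\xi$ exceed $\frac12D^{1/2}$ in modulus. This has probability at most $(Cn^2/D)^r\le D^{-r/2}$.

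Suppose next that a bad vector $v$ has $|v_j|\le2/D$ at $r$ light indices. Replacing these coordinates by zero gives a vector $v'$ with $|v'|\ge\frac12$ and $\dist(Hv',F)\le2n^2D^{-1/2}$. By Lemma \ref{nogaps}, this has probability at most $D^{-sr/8}$.

We discard both events. Then at most $2r$ indices are heavy, and every bad vector has at most $3r$ coordinates of modulus at most $2/D$.

\medskip
\emph{Step 3. Reduction to an integral.} Let $\Omega$ be the set of $w\in[-3,3]^n$ that have at most $3r$ coordinates of modulus less than $1/D$ and at least $n/4$ coordinates in $t^{-1}S^+$. By \eqref{sparse},
\begin{equation}\label{volume}
|\Omega|\le12^nt^{-\kappa n/4}.
\end{equation}
For each set $R$ of at least $n-2r$ indices, apply \eqref{pivot} to the coordinate projection of $F$ onto $\R^R$. This gives a pivot set $P\subset R$ with $|P|\le r/2$. Let $\mathcal E(R,w)$ be the event that
$$\Big|(Hw)_i-\sum_{l\in P}c_{il}(Hw)_l\Big|\le D/t\qquad\text{for all }i\in R.$$

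Suppose that $v$ is bad, and let $R$ be the set of light indices. Every $w$ in the cube $v+[-1/t,1/t]^n$ belongs to $\Omega$. Moreover $|(H(w-v))_i|\le nD^{1/2}/t$ for $i\in R$, so $\mathcal E(R,w)$ holds. By Markov's inequality, the probability that remains to be estimated is at most
\begin{equation}\label{firstmoment}
\sum_Rt^n\int_\Omega\P(\mathcal E(R,w))\,dw.
\end{equation}

Fix $R$. For a set $J$ of indices disjoint from $P$, put
$$Z_J(w)=\int_{-t}^t\prod_{j\in J}|\varphi(xw_j)|\,dx.$$
By Esseen's inequality (\cite{Ess66}), a sum $\sum_{j\in J}w_j\xi_j$ with independent copies $\xi_j$ of $\xi$ falls in any given interval of length $1/t$ with probability $\lesssim Z_J(w)/t$.

Suppose that $|J|\le r/2$. Choose $\ell$ indices $i\in R\setminus(P\cup J)$, and condition on all the variables except those in the positions $(i,j)$ with $j\in J$. In the symmetric model these variables also occur in the rows indexed by $J$, but those rows are neither chosen rows nor pivot rows. The $\ell$ chosen inequalities are therefore conditionally independent in both models, and
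\begin{equation}\label{rows}
\P(\mathcal E(R,w))\le\big(CDZ_J(w)/t\big)^\ell.
\end{equation}
This way of finding independence in a symmetric matrix is also used in \cite{Ver14}.

\medskip
\emph{Step 4. The choice of $J$.} Given $w\in\Omega$, begin with $J=\emptyset$, for which $Z_J=2t$. As long as $Z_J>t^{\kappa/8}$ and some $j\notin P\cup J$ satisfies $Z_{J\cup\{j\}}<Z_J/D$, add the least such $j$ to $J$. The process stops with $|J|\le2/\gamma\le r/2$.

Consider first those $w$ for which it stops with $Z_J\le t^{\kappa/8}$. By \eqref{volume} and \eqref{rows}, their contribution to the term of \eqref{firstmoment} indexed by $R$ is at most
$$t^n\cdot12^nt^{-\kappa n/4}\big(CDt^{\kappa/8-1}\big)^\ell\le C^nt^{(9\gamma-\kappa/8)n}\le C^nt^{-\kappa n/10}.$$

For the remaining $w$ we have $Z_J>t^{\kappa/8}$. Let $\nu$ be the probability measure on $[-t,t]$ with density $Z_J^{-1}\prod_{j\in J}|\varphi(xw_j)|$, and let $V$ be the corresponding set in Lemma \ref{expansion}. Both depend only on $(w_j)_{j\in J}$. By the stopping rule, $w_j\in V$ for every $j\notin P\cup J$ with $|w_j|\ge1/D$. There are at least $\ell$ such indices.

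Fix $J$ and a set of $\ell$ such indices, which can be done in at most $4^n$ ways, and integrate in these $\ell$ coordinates first. Lemma \ref{expansion} gives
$$|V|\cdot DZ_J\lesssim D^{19/s}Z_J^{-\beta}\le D^{19/s}t^{-\kappa\beta/8}.$$
By \eqref{rows}, the contribution of these $w$ is at most
$$C^nt^{n-\ell}\big(D^{19/s}t^{-\kappa\beta/8}\big)^\ell\le C^nt^{(27\gamma/s-\kappa\beta/16)n}\le C^nt^{-\kappa\beta n/32}.$$
There are at most $2^n$ sets $R$, so \eqref{firstmoment} is at most $t^{-cn}$.
\end{proof}

\subsection{Proof of the linear law (Theorem \ref{linear})}

Let $H=A_n+M$. Given $F$, let $T_\eta$ be the least number $t=2^jN^C\eta^{-1/\kappa}$, $j\ge0$, for which the conclusion of Proposition \ref{local} holds. It depends on $H$ only through the subspace $H^{-1}(F)$. For $n\ge n_0$ the proposition gives
\begin{equation}\label{Tmoment}
\E\,T_\eta^{14}\lessapprox\eta^{-14/\kappa}.
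\end{equation}

Let $B$ consist of the first $n-1$ rows of $H$. Denote its singular values by $\sigma_1\ge\dots\ge\sigma_{n-1}=\sigma$. We first show that
\begin{equation}\label{rect}
\P(\sigma\le\rho)\lessapprox\rho^2\qquad\text{for all }\rho>0.
\end{equation}
If $\sigma\le\rho$, then some row of $B$, say the $i$th, lies within $\sqrt n\rho$ of the span of the other $n-2$ rows of $B$. The orthogonal complement of this span is $H^{-1}(F)$ with $F=\operatorname{span}(e_i,e_n)$. Condition on these $n-2$ rows and choose a plane in the complement. The projection of the $i$th row onto this plane has a characteristic function of modulus at most $|\theta|^{-3}$ for $|\theta|\ge T_1$. It therefore has a density $\lesssim T_1^2$. Summing over $i$ and using \eqref{Tmoment} proves \eqref{rect}. In particular $\sigma>0$ almost surely, and $\Lambda=1+1/\sigma$ satisfies
\begin{equation}\label{Lmoment}
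\E\,\Lambda^{7/4}\lessapprox1.
\end{equation}

From now on take $F=\R e_n$ and condition on $B$. Let $v$ be a unit vector in $\ker B$, let $u_1,\dots,u_{n-1}$ be the right singular vectors of $B$, and let $X$ be the last row of $H$. As in \cite{SSS25}, we describe $\sigma_n(H)$ by a rank one perturbation formula. For $0\le\eps<\sigma$, put
$$\chi_\eps(x)=\Big(1+\sum_{i<n}\frac{\langle x,u_i\rangle^2}{\sigma_i^2-\eps^2}\Big)^{1/2}.$$
If $0<\eps<\sigma$, then $G=B^TB-\eps^2$ has one negative and $n-1$ positive eigenvalues. Thus $H^TH-\eps^2=G+XX^T$ fails to be positive definite exactly when its determinant $(1+\langle G^{-1}X,X\rangle)\det G$ is nonpositive. This says that
\begin{equation}\label{secular}
\sigma_n(H)\le\eps\quad\Longleftrightarrow\quad|\langle X,v\rangle|\le\eps\chi_\eps(X).
\end{equation}

The two sides of the last inequality are dependent, so we localize $X$. Partition $\R^n$ into the cubes $Q$ obtained by translating products of intervals from $\mathcal D_\eta$ by the last row of $M$. Let $x_Q$ be the center of $Q$. By independence and finiteness of the variance,
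$$\sum_Q(1+|x_Q|^2)\big|\E\,1_Q(X)e^{it\langle X,v\rangle}\big|\lessapprox\max_j\prod_{i\ne j}m_\eta(tv_i).$$
The maximum is at most $1$, and it is at most $|t|^{-3}$ when $|t|\ge T_\eta$. By Fourier inversion, the measures $\P(X\in Q,\ \langle X,v\rangle\in\cdot\,)$ have $C^1$ densities $p_Q$, and
\begin{equation}\label{densities}
\sum_Q(1+|x_Q|^2)\big(\|p_Q\|_\infty+\|p_Q'\|_\infty\big)\lessapprox T_\eta^2,\qquad\sum_Qp_Q(0)\lesssim T_1.
\end{equation}
The second bound holds because $\sum_Qp_Q$ is the density of $\langle X,v\rangle$, whose characteristic function has modulus at most $|t|^{-3}$ for $|t|\ge T_1$. Define
$$\Gamma_\eta=2\sum_Q\chi_0(x_Q)p_Q(0).$$
Since $\chi_0(x)\le\Lambda(1+|x|)$, we have $\Gamma_\eta\lessapprox\Lambda T_\eta^2$. We claim that for $0<\eps\le1$,
\begin{equation}\label{conditional}
\big|\eps^{-1}\P(\sigma_n(H)\le\eps\mid B)-\Gamma_\eta\big|\lessapprox\eta\Lambda T_1+\eps^{1/2}\Lambda^{3/2}T_\eta^2.
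\end{equation}

If $\sigma<2\eps$, then $\eps\Lambda\ge\frac12$, and both $\eps^{-1}$ and $\Gamma_\eta$ are $\lessapprox\eps^{1/2}\Lambda^{3/2}T_\eta^2$.

If $\sigma\ge2\eps$, then $\eps\Lambda\le\frac32$ and $\chi_0\le\chi_\eps\le(1+\eps/\sigma)\chi_0$. The function $\chi_0$ is Lipschitz with constant $1/\sigma$, so for $x\in Q$,
$$|\chi_\eps(x)-\chi_0(x_Q)|\le\sqrt n\,\eta\Lambda+\eps\Lambda^2(1+|x_Q|).$$
By \eqref{secular}, there is a number $h_Q$ between the infimum and the supremum of $\chi_\eps$ on $Q$ such that
$$\P(\sigma_n(H)\le\eps,\ X\in Q\mid B)=\int_{-\eps h_Q}^{\eps h_Q}p_Q=2\eps h_Qp_Q(0)+O\big(\eps^2h_Q^2\|p_Q'\|_\infty\big).$$
Here $h_Q\lessapprox\Lambda(1+|x_Q|)$. Summing over $Q$ and using \eqref{densities}, we find that the left side of \eqref{conditional} is $\lessapprox\eta\Lambda T_1+\eps\Lambda^2T_\eta^2$. As $\eps\Lambda\le\frac32$, the claim follows.

Take expectations in \eqref{conditional}. By \eqref{Tmoment}, \eqref{Lmoment} and H\"older's inequality with exponents $7/6$ and $7$, the function $g(\eps)=\eps^{-1}\P(\sigma_n(H)\le\eps)$ satisfies
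$$|g(\eps)-\E\,\Gamma_\eta|\lessapprox\eta+\eps^{1/2}\eta^{-2/\kappa}.$$
Given $0<\eps'\le\eps\le1$, apply this to both $\eps$ and $\eps'$ with the same $\eta=\eps^{\kappa/6}$. We obtain
\begin{equation}\label{cauchy}
|g(\eps)-g(\eps')|\lessapprox\eps^{s/60}.
\end{equation}
Hence $\lambda=\lim_{\eps\to0}g(\eps)$ exists and $|g(\eps)-\lambda|\lessapprox\eps^{s/60}$. Since $g(1)\le1$, we also have $\lambda\lessapprox1$. \qed

\subsection{Proof of the characterization (Corollary \ref{main})}

Put $g_n(\eps)=\eps^{-1}\P(\sigma_n(A_n)\le\eps n^{-1/2})$ and $\delta_n=e^{-\sqrt n}$. By \eqref{cauchy},
\begin{equation}\label{transfer}
\sup_{0<\eps\le\delta_n}|g_n(\eps)-g_n(\delta_n)|\le n^C\delta_n^{s/60}\longrightarrow0.
\end{equation}
For large $n$, Theorem \ref{RV} gives $g_n(\eps)\le C+q^n/\delta_n\lesssim1$ when $\eps\ge\delta_n$, and \eqref{transfer} extends this to all $\eps>0$. The finitely many remaining $n\ge n_0$ are covered by Theorem \ref{linear}. This proves \eqref{noerror}.

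For \eqref{universal}, it suffices to show that the ratio tends to $1$ along every sequence $\eps_n>0$. After passing to subsequences, there are three cases. If $\eps_n$ is bounded below, we use the theorem of Tao and Vu quoted in the introduction. If $\eps_n\to0$ and $\eps_n\ge\delta_n$, we use Theorem \ref{SSS} and the fact that $\Psi(\eps)/\eps\to1$ as $\eps\to0$. In particular $g_n(\delta_n)\to1$, so the case $\eps_n<\delta_n$ follows from \eqref{transfer}. The assertion about the constant holds because $\Psi(\eps)\le\eps$.

For the converse, suppose that all entries in the first two rows lie in $[x-\rho,x+\rho]$. These rows are then within $2\sqrt n\rho$ of each other, so $\sigma_n\le\sqrt{2n}\,\rho$. Thus \eqref{noerror} implies that
$$\P(|\xi-x|\le\rho)^{2n}\le\sqrt2\,Cn\rho,$$
which is \eqref{holder} with exponent $\frac1{2n}$. Finally, \eqref{universal} implies \eqref{noerror} for large $n$. \qed

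\section{Proof of the symmetric results (Theorem \ref{wegner} and Corollary \ref{mainsym})}

Write
$$H=W_n+M=\begin{pmatrix}h&X^T\\X&B\end{pmatrix},\qquad\Phi(E)=h-E-\langle(B-E)^{-1}X,X\rangle,$$
so that $(H-E)^{-1}_{11}=1/\Phi(E)$. Here $h$, $X$ and $B$ are independent, and $B$ has size $n'=n-1$. Throughout, $E$ and $E'$ lie in $[-2,2]$.

We first record the elementary bound
\begin{equation}\label{crude}
\P\big(\sigma_{n'}(B-E)\le\rho\big)\le nK(2n\rho)^s.
\end{equation}
Indeed, a unit eigenvector with eigenvalue within $\rho$ of $E$ has a coordinate, say the $j$th, whose square is at least $1/n$. Then $\operatorname{Im}(B-E-i\rho)^{-1}_{jj}\ge\frac1{2n\rho}$. This matrix entry equals $1/(B_{jj}-z)$ with $z$ independent of $B_{jj}$, so \eqref{holder} applies. In particular, $\Phi(E)$ is almost surely defined for each $E$.

\begin{lemma}\label{schur}
The function $\psi_E(t)=\E e^{it\Phi(E)}$ satisfies $|\psi_E(t)|\lessapprox(1+|t|)^{-3}$.
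\end{lemma}

\begin{proof}
We may assume that $t\ge N^C$ with $C$ large. We decouple the quadratic form, as in \cite{CTV06} and \cite{Ver14}. Split the indices into two sets $I$ and $I'$, each of size at least $(n'-1)/2$. Let $Y$ be the restriction to $I$ of $X-X'$, extended by zero, where $X'$ is an independent copy of $X$. Cauchy--Schwarz in $B$ and in the coordinates of $X$ indexed by $I'$ gives
$$|\psi_E(t)|^2\le\E\prod_{j\in I'}|\varphi(\theta_j)|,\qquad\theta=2t(B-E)^{-1}Y.$$

The probability that at least $n'/5$ rows of $B-E$ have an entry of modulus greater than $t^{1/8}$ is at most $(Cn^2t^{-1/4})^{n'/10}$. The probability that $|Y_i|<t^{-1/8}$ for at least $n'/5$ indices $i\in I$ is at most $2^n(Kt^{-s/8})^{n'/5}$. Outside these events, some $i\in I$ has neither property. The $i$th coordinate of the equation $(B-E)\theta=2tY$ then gives
$$|\theta|\ge2t^{3/4}n^{-1/2}\ge t^{1/2}.$$

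Condition on $Y$ and apply Proposition \ref{local} to $B-E$, with $F=\R Y$, with $\eta=1$, and with $t^{1/2}$ in place of $t$. Outside a further event of probability $t^{-cn}$, at least $|I'|-n'/4\ge n'/5$ indices $j\in I'$ satisfy $|\varphi(\theta_j)|\le t^{-\kappa/4}$. Altogether $|\psi_E(t)|^2\le t^{-cn}$, which is at most $t^{-6}$ for $n\ge n_0$.
\end{proof}

It follows that $\Phi(E)$ has a continuous density $p_E$ with $\|p_E\|_\infty\lessapprox1$. Let $0<\delta=|E-E'|\le1$. By \eqref{crude} and Chebyshev's inequality, the quantities $\|(B-E)^{-1}\|$, $\|(B-E')^{-1}\|$ and $|X|$ are all at most $\delta^{-1/8}$, except with probability $\lessapprox\delta^{s/8}$. When these bounds hold, the resolvent identity gives $|\Phi(E)-\Phi(E')|\le2\delta^{1/2}$. Hence
$$|\psi_E(t)-\psi_{E'}(t)|\lessapprox\min\big\{(1+|t|)\delta^{s/8},\ (1+|t|)^{-3}\big\}\le\delta^{s/32}(1+|t|)^{-2}.$$
Integrating in $t$, we obtain
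\begin{equation}\label{continuity}
|p_E(0)-p_{E'}(0)|\lessapprox|E-E'|^{s/32}.
\end{equation}

We identify $p_E(0)$ by spectral averaging. Let $\mu_y$ be the spectral measure of $H+ye_1e_1^T$ at the vector $e_1$. Its Stieltjes transform is $1/(\Phi+y)$, and the rational function $\Phi$ is strictly decreasing between its poles. Thus $\mu_y$ consists of a mass $1/|\Phi'(E)|$ at each solution of $\Phi(E)=-y$. For continuous $f$ supported in $[-2,2]$, a change of variables gives
$$\frac1{2\rho}\int_{-\rho}^\rho\int f\,d\mu_y\,dy=\frac1{2\rho}\int f(E)\,1_{\{|\Phi(E)|\le\rho\}}\,dE.$$
Take expectations and let $\rho\to0$. By bounded convergence,
$$\E\int f\,d\mu_0=\int f(E)\,p_E(0)\,dE.$$
The eigenvalue counting measure of $H$ is the sum of its spectral measures at $e_1,\dots,e_n$, and the same argument applies to each of them. Together with the bound on $p_E$ and \eqref{continuity}, this proves Theorem \ref{wegner}.

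\medskip
We turn to Corollary \ref{mainsym}, so that $M=0$. Let $\mathcal N(\eps)$ be the number of eigenvalues of $W_n$ in $[-\eps,\eps]$. Put $\delta_n=e^{-\sqrt n}$ and $r=\lceil4/s\rceil$. If $\mathcal N(\delta_n)>r$, then the span of the corresponding eigenvectors contains a unit vector $v$ with $r$ zero coordinates, and $|W_nv|\le\delta_n$. By Lemma \ref{nogaps} with $F=\{0\}$, this has probability at most $n^C\delta_n^2$. Using \eqref{CJMS}, we get
$$\E\,\mathcal N(\delta_n)\le r\,\P(\sigma_n(W_n)\le\delta_n)+n^C\delta_n^2\lesssim\sqrt n\,\delta_n.$$
So the average of $\varrho$ over $[-\delta_n,\delta_n]$ is $\lesssim\sqrt n$. By Theorem \ref{wegner}, its oscillation on this interval is at most $n^C\delta_n^{s/32}\lesssim1$. Consequently, for $\eps\le\delta_n$,
$$\P(\sigma_n(W_n)\le\eps)\le\E\,\mathcal N(\eps)\lesssim\sqrt n\,\eps.$$
For $\eps>\delta_n$ the same bound on the probability follows directly from \eqref{CJMS}, since $q^n\lesssim\delta_n$. The converse follows by considering the first two rows, exactly as in the proof of Corollary \ref{main}. \qed

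\end{document}
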